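\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\D}{\mathcal D}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Thurston's realization theorem fails in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there are centrally symmetric lattice polytopes in $\R^3$, with all vertices congruent modulo $2$, which are not the dual unit ball of the Thurston norm of any $3$--manifold. Thurston showed that there are no such polygons. Hence his realization theorem holds exactly in dimensions at most two.
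\end{abstract}

\section{Introduction}

The Thurston norm $x_M$ of a compact oriented $3$--manifold $M$ was introduced in \cite{T}. It is a seminorm on $H^1(M;\R)\cong H_2(M,\partial M;\R)$, whose value on an integral class is the least complexity $\chi_-$ of a dual surface. Link Floer homology detects this norm, by Ozsv\'ath and Szab\'o \cite{OS} for links in $S^3$ and by Ni \cite{Ni} for links in rational homology spheres.

A basic problem is to decide which norms occur. Call a norm on $\R^n$ a {\it Thurston norm} if it corresponds to $x_M$ under an isomorphism $\Z^n\cong H^1(M;\Z)$, for some compact connected oriented $M$. We allow any boundary. Call a norm {\it admissible} if its dual unit ball is a polytope whose vertices are integral and congruent modulo $2$. When $\partial M$ is empty or consists of tori, $x_M$ is admissible as soon as it is nondegenerate.

Thurston proved that every admissible norm on $\R^2$ is a Thurston norm \cite[Theorem 6]{T}. Sane \cite{Sa} realized a family of norms in every even dimension, and Cigna \cite{C} described the norms of graph manifolds. Whether Thurston's theorem holds in higher dimensions is asked in \cite{Sa}; see also the survey \cite{Kit}.

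We will show that it fails in every dimension $n\ge3$. Given integers
$$k_1<k_2<\dots<k_m,\qquad k_1+\dots+k_m=1,$$
define a norm on $\R^n$ by
$$\|\phi\|_{\mathbf k}=\max\Big\{\sum_{i=1}^m|\phi_1+k_i\phi_2|,\ \ |m\phi_1+\phi_2|+2|\phi_3|\Big\}+2\sum_{j=4}^n|\phi_j|.$$
It is admissible, since all the linear functions which define it are congruent to $m\phi_1+\phi_2$ modulo $2$.

\begin{thm}\label{main}
Let $n\ge3$, $\Lambda\ge1$ and $m\ge9n+128\Lambda^2+5$ be integers. There is an integer $R=R(n,\Lambda,m)$ with the following property. If one of the norms $\|\cdot\|_{\mathbf k},2\|\cdot\|_{\mathbf k},\dots,\Lambda\|\cdot\|_{\mathbf k}$ is a Thurston norm, then
$$n_2k_2+\dots+n_{m-1}k_{m-1}=0$$
for some integers $n_i$, not all zero, with $|n_i|\le R$.
\end{thm}

Most choices of $\mathbf k$ satisfy no such relation. For example, take $k_i=(R+1)^i$ for $i\ge2$, and let $k_1$ be determined by the sum. Together with Thurston's theorem and the elementary case $n=1$, this gives

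\begin{cor}\label{sharp}
Every admissible norm on $\R^n$ is a Thurston norm if and only if $n\le2$. For each $n\ge3$ and each $\Lambda$, there are infinitely many admissible norms on $\R^n$ none of whose first $\Lambda$ multiples is a Thurston norm.
\end{cor}

\begin{rem}
For $n=3$ and $\Lambda=1$ one can take $m=160$. We do not estimate $R$. Taking $\Lambda=2$ gives counterexamples which are even on the lattice, as the norm of a closed manifold must be.
\end{rem}

\begin{rem}
The theorem restricts link Floer homology as well. Let $L$ be an $n$--component link in a rational homology sphere, with meridians $\mu_i$. Let $y$ be the support function of $\widehat{HFL}$, as in \cite{Ni}. If the function $2y(h)-\sum_i|h\cdot[\mu_i]|$ is positive for $h\ne0$, then by \cite[Theorem 1.1]{Ni} it is the Thurston norm of the exterior. So it is never isomorphic to one of the norms excluded by Theorem \ref{main}.
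\end{rem}

The proof is a count of parameters. Suppose $M$ realizes $\|\cdot\|_{\mathbf k}$. The first and third coordinate classes have norms independent of $\mathbf k$. We cut $M$ along surfaces dual to them, and remove a neighborhood of the double curves. What remains has bounded complexity, apart from pieces on which the second class vanishes. So $\mathbf k$ can only be recorded in the way the neighborhood is glued back. Since $\sum k_i$ is prime to $m$, the number of gluing tori can be bounded independently of $m$. There are then too few parameters to produce $m-2$ independent slopes.

In Section 2, we construct the surfaces along which we cut. Section 3 proves the statement about bounded complexity, using Johannson's characteristic submanifold \cite{J}. Section 4 reviews the $L^2$--torsion of Friedl and L\"uck, which lets us control the regluing. We prove the main theorem in Section 5.

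\section{Stacks of norm minimizing surfaces}

In this section and the next, $M_0$ is a compact, connected, oriented, irreducible $3$--manifold with incompressible boundary and nondegenerate Thurston norm. We let $M=M_0$ if $M_0$ is closed. Otherwise $M$ is the double of $M_0$. Thus $M$ is closed and irreducible. We write $x=x_M$.

A class in $H^1(M;\Z)$ is {\it symmetric} if it is pulled back from $M_0$ by the folding map. On such classes $x$ equals $x_{M_0}$ in the closed case and $2x_{M_0}$ otherwise. For the latter, cut an incompressible surface along $\partial M_0$. When $N$ is a piece of $M$, we write $x_N(\phi)$ for $x_N(\phi|_N)$.

\begin{defn}
Suppose $x(\sigma)>0$. A {\it $\sigma$--stack} is a nonempty disjoint union $\bS$ of norm minimizing surfaces dual to $\sigma$, all of whose components have $\chi<0$. These surfaces are its {\it layers}. The components of $M$ cut along $\bS$ are its {\it slabs}.
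\end{defn}

Stacks are a variant of the facet surfaces of Agol and Zhang \cite{AZ}. They are incompressible, so slabs are irreducible and have incompressible boundary. The next result is related to Scharlemann's work on the sutured norm \cite{Sc}.

\begin{prop}\label{add}
Let $\bS$ be a $\sigma$--stack. Suppose $x(\phi+j\sigma)=x(\phi)+|j|x(\sigma)$ for all $j\in\Z$. Then $x(\phi)=\sum_Nx_N(\phi)$, where $N$ runs over the slabs.
\end{prop}

\begin{proof}
An incompressible norm minimizing surface for $\phi$ can be made to meet $\bS$ in essential circles. This gives $x(\phi)\ge\sum x_N(\phi)$.

For the converse, choose in each slab a norm minimizing surface for $\phi$ with essential boundary and no sphere or disk components. Let $F$ be their union. Insert a collar $\bS\times[0,1]$ between the slabs. There is a map $\theta\colon M\to\R/\Z$ representing $\phi$, whose zero set meets the slabs transversely in $F$, and which on the collar has the form
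$$\theta(p,t)=f(p)+t\,u(p),\qquad u\colon\bS\to\R.$$
Take an integer $j>\max|u|$ and replace $u$ by $u\pm j$. The zero sets $F_\pm$ of the new maps are dual to $\phi\pm j[\bS]$.

In the collar, $F_+$ and $F_-$ project to $\bS$ by immersions. Together they cover almost every point $2j$ times. Along each boundary curve they lie on opposite sides. So the Gauss--Bonnet formula gives
$$\chi(F_+)+\chi(F_-)=2\chi(F)+2j\chi(\bS).$$
No component of $F_\pm$ is a sphere. Indeed, a closed component inside the collar covers a component of $\bS$. A sphere meeting $F$ would contain a disk in the collar bounded by an essential curve. Hence
$$2x(\phi)+2j\,x([\bS])=x(\phi+j[\bS])+x(\phi-j[\bS])\le2\chi_-(F)+2j\,x([\bS]).\qedhere$$
\end{proof}

\begin{lem}\label{exist}
Suppose $\sigma\ne0$ and $\psi$ are symmetric, and $x(q\sigma\pm\psi)=q\,x(\sigma)$ for some integer $q>0$. Then there is a $\sigma$--stack such that $x_N(\psi)=0$ for every slab $N$, and each slab meets at most two layers.
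\end{lem}

\begin{proof}
In $M_0$, choose incompressible, boundary-incompressible, norm minimizing surfaces for $q\sigma\pm\psi$, without spheres or disks. Make them meet in essential arcs and circles. Let $S_\pm$ be the corresponding surfaces in $M$, and let $S^\sharp$ be their oriented sum. It has no sphere components, is dual to $2q\sigma$, and is norm minimizing.

The tori in $S^\sharp$ come from annuli and tori in $M_0$. Those are null-homologous, since $x_{M_0}$ is nondegenerate. So we may discard all the tori. What remains is still dual to $2q\sigma$. Its complementary components can therefore be labelled by $\Z/2q$, so that crossing the surface positively adds $1$ to the label. The parts lying between consecutive labels are the $2q$ layers of a stack, and each slab meets at most two of them.

Now $S_+$ is isotopic to a union of subsurfaces of $S^\sharp$ and of annuli, one for each circle of $S_+\cap S_-$. Thus in a slab $N$ its class is represented by these annuli together with pieces of the discarded tori. All these pieces have $\chi=0$, so $x_N(q\sigma+\psi)=0$. Finally $\sigma|_N=0$.
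\end{proof}

For the rest of this section and the next, we assume that there are symmetric classes $\tau,\eta,\sigma$ and positive integers $m,\lambda,q$ such that, with $\psi=m\eta-\tau$,
\begin{equation}\label{hyp}
x(a\tau+c\sigma+j\psi)=\lambda(m|a|+2|c|)\qquad\text{whenever}\quad q|j|\le\max\{|a|,|c|\}.
\end{equation}

\begin{prop}\label{stacks}
There are a $\sigma$--stack $\bS$ with at most $2\lambda$ layers and a $\tau$--stack $\bT$ with at most $4\lambda$ layers, such that $x_N(\psi)=0$ for every slab $N$ of either stack.
\end{prop}

\begin{proof}
Start with a $\sigma$--stack from Lemma \ref{exist}. Call a slab {\it active} if $x_N(\tau)>0$. Since $x_N(\psi)=0$, we have
$$x_N(\tau)=x_N(m\eta)=m\,x_N(\eta)\in m\Z.$$
By Proposition \ref{add} these numbers add up to $\lambda m$. So there are at most $\lambda$ active slabs. Let $\bS$ consist of the layers which meet an active slab. There are at most $2\lambda$ of them.

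The active slabs are still slabs of $\bS$. The sums of $x_N(\tau)$ and of $x_N(q\tau+\psi)$ over them are already $x(\tau)$ and $q\,x(\tau)=x(q\tau+\psi)$. Apply Proposition \ref{add} to $\bS$ and these two classes. Both have norm zero on every other slab of $\bS$, and hence so does $\psi$.

For $\bT$, exchange the roles of $\sigma$ and $\tau$. This time there are at most $x(\sigma)=2\lambda$ active slabs.
\end{proof}

Note that $|\chi(\bS)|\le4\lambda^2$, independently of $m$.

\section{Classes of bounded norm}

Let $b=b_1(M)$. In this section, {\it bounded} means bounded in terms of $b,\lambda$ and $m$ only. In particular the bounds do not depend on $q$.

\begin{prop}\label{bounded}
There is a decomposition $M=M'\cup M''$ along disjoint tori, where possibly $M'=M$, with the following properties.
\begin{enumerate}
\item Each torus contains a curve which is nontrivial in $\pi_1(M)$ and on which $\sigma$ and $\tau$ vanish. If $M'\ne M$, each component $W$ of $M'$ or $M''$ has a chosen curve $c_W\subset\partial W$ of this kind.
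\item $x_W(\sigma)=0$ for each component $W$ of $M''$.
\item There are classes $u_1=\tau|_{M'},\ u_2=\sigma|_{M'},\ u_3,\dots,u_r\in H^1(M';\Z)$, with
$$r\le3b+32\lambda^2+2,$$
whose rational span contains $\eta|_{M'}$. The numbers $x_{M'}(u_i)$, and $|u_i(c_W)|$ for $W\subset M'$, are bounded.
\end{enumerate}
\end{prop}

Take $\bS$ and $\bT$ from Proposition \ref{stacks}, and isotope them to meet in the least possible number of circles. These {\it double curves} are essential in both surfaces. They cut $\bS$ and $\bT$ into {\it faces}, and $\bS\cup\bT$ cuts $M$ into {\it regions}. A face is either an annulus or has $\chi<0$. In the second case we call it {\it hyperbolic}. The total Euler characteristic of the faces is bounded.

By Proposition \ref{add}, the faces of $\bT$ form a norm minimizing surface in each slab of $\bS$, and vice versa. It follows that the faces are boundary-incompressible in these slabs. Indeed, a boundary compression of a hyperbolic face would lower $\chi_-$. A boundary-compressible annulus would be boundary-parallel, contradicting minimality.

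So let $X$ be a region. It is irreducible and its faces are incompressible. A disk in $X$ whose boundary crosses the double curves exactly twice is trivial, by the last paragraph. No disk crosses them exactly three times, since faces of $\bS$ and $\bT$ alternate. Thus the faces form a useful boundary pattern in the sense of \cite{J}. A {\it square} is a disk in $X$ whose boundary crosses the double curves four times.

In the slabs of $\bS$, represent $\psi$ by a disjoint union $A$ of essential annuli and tori. Isotope $A$ to meet $\bT$ minimally. Then $A\cap X$ consists of essential squares, annuli and tori, because a compression would either be a compression of $A$ in its slab or reduce the intersection. In the same way, represent $\psi$ in the slabs of $\bT$ by a surface $B$ meeting $\bS$ minimally.

For a hyperbolic face $f$, put
$$I_f=B\cap f\quad\text{if }f\subset\bS,\qquad\qquad I_f=A\cap f\quad\text{if }f\subset\bT.$$
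This system of arcs and circles represents $\psi|_f$. The point of the definition is that it is the same system when seen from either side of $f$. The next lemma produces one surface in $X$ which is compatible with all the $I_f$.

\begin{lem}\label{mix}
Suppose the region $X$ has a hyperbolic face. There is a disjoint union $F_X\subset X$ of squares, annuli and tori such that $\psi$ vanishes on $X-F_X$, and such that $F_X\cap f$ can be isotoped in $f$ to miss $I_f$, for each hyperbolic face $f$ of $X$.
\end{lem}

The isotopies here may slide endpoints along $\partial f$.

\begin{proof}
Let $\Sigma\subset X$ be the characteristic submanifold \cite[Sections 5, 9 and 10]{J}. Its frontier consists of squares, annuli and tori. Each component is either a Seifert fibered space meeting the faces in unions of fibers, or an $I$--bundle. The lids of an $I$--bundle lie in faces, and its sides lie in faces or in the frontier. Any disjoint union of essential squares, annuli and tori can be moved into $\Sigma$ by an isotopy preserving the faces, so that each component is vertical or horizontal.

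Do this separately for $A\cap X$ and $B\cap X$, and call the results $A'$ and $B'$. A horizontal component would force $X=\Sigma$ and leave no room for a hyperbolic face. So $A'$ and $B'$ are vertical.

Suppose an $I$--bundle has one lid in $\bS$ and the other in $\bT$. No face is adjacent to both a face of $\bS$ and a face of $\bT$, so all its sides are in the frontier. If the lids had $\chi<0$, replacing the lid in $\bT$ by the frontier would lower $\chi_-$ in a slab of $\bS$. Hence the lids are annuli, and we regard this component as Seifert fibered.

Let $F_X$ be the union of the frontier of $\Sigma$, the part of $A'$ in the $I$--bundles with lids in $\bT$, and the part of $B'$ in all other components. Each component of $X-F_X$ misses $A'$ or misses $B'$, so $\psi$ vanishes on it.

Let $f\subset\bS$ be a hyperbolic face. The frontier misses $B'$, and the components of $B'$ can be pushed off $B'$. The components of $A'$ which we used meet $f$ in fibers of the sides of $I$--bundles, and these are parallel to the arcs of $B'$ there. So $F_X\cap f$ can be moved off $B'\cap f$, which is isotopic to $I_f$.

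For $f\subset\bT$, the same argument applies with $A'$ and $B'$ exchanged. We need only add that in a Seifert fibered component both surfaces meet $f$ in parallel circles.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
Let $Y$ be a regular neighborhood of the union of the double curves, the annular faces, and the regions with no hyperbolic face. Its boundary consists of tori, each containing curves parallel to a double curve. Let $M'$ be the union of those components of $\overline{M-Y}$ which contain a hyperbolic face of $\bS$, and let $M''=\overline{M-M'}$. Choose each $c_W$ parallel to a double curve and disjoint from the hyperbolic faces. Then (1) holds. So does (2), since $\bS\cap M''$ consists of annuli.

We first bound $b_1(M')$. The stack $\bS$ has at most $4\lambda^2$ hyperbolic faces, with at most $12\lambda^2$ boundary circles in all. Each component of $Y$ contains a double curve. Moving from it along annular faces of $\bS$, we reach one of these circles. Therefore $M'$ has at most $4\lambda^2$ components and $M''$ has at most $12\lambda^2$. The dual graph of the decomposition has first Betti number at most $b$, so there are at most $b+16\lambda^2$ tori. The Mayer--Vietoris sequence gives
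\begin{equation}\label{betti}
b_1(M')\le3b+32\lambda^2.
\end{equation}

The hyperbolic faces cut $M'$ into a bounded number of truncated regions, which we still call $X$. By (\ref{betti}), each has bounded first Betti number. The class $\psi|_X$ is a combination of the components of $F_X$. Keep only a subfamily forming a basis of their span in $H^1(X;\Q)$. Now $F_X$ has boundedly many components, and $\psi$ still vanishes on $X-F_X$.

In each $I_f$, keep one component from each isotopy class. Then $I_f$ has boundedly many components, and $\psi|_f$ is a combination of them. The truncated hyperbolic faces of $X$ are disjoint, being separated by annuli in $\partial M'$. So an isotopy of $X$ makes $F_X$ miss all the $I_f$ at once. Let $I$ be the union of the $I_f$.

Let $Z_X$ be the union of $F_X$ and the hyperbolic faces of $X$. Each of these faces is cut by a bounded number of disjoint arcs and circles. So $Z_X$ has a triangulation with boundedly many triangles, in which $I\cap X$ and $Z_X\cap\partial M'$ are subcomplexes. Each face is triangulated twice, once from each side. We require the two triangulations to agree only on $I$.

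We claim that $\psi|_{M'}$ is dual to a relative cycle made of these triangles. Choose a dual relative cycle meeting each face $f$ in a combination of the components of $I_f$. It is a sum of chains $z_X\subset X$ with boundary in $I\cup\partial M'$. By duality, the image of $z_X$ in
$$H_2(X,\partial X\cup F_X)\cong H^1(\operatorname{int}X-F_X)$$
is the restriction of $\psi$, which is zero. By the exact sequence of a triple, $z_X$ is homologous relative to $I\cup\partial M'$ to a simplicial chain of $Z_X$. This proves the claim.

The condition that a combination of our triangles be a cycle relative to $\partial M'$ is a system of linear equations. It has boundedly many unknowns and bounded coefficients. By Cramer's rule, its solution space is spanned by bounded integral solutions. Let $u$ be the class dual to one of these. It has bounded Gromov norm, so $x_{M'}(u)$ is bounded by Gabai's theorem \cite[Corollary 6.18]{G}. Also $u(c_W)$ is bounded. For $c_W$ misses the faces, and it has algebraic intersection number at most $4$ with each component of each $F_X$.

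Choose $u_3,\dots,u_r$ among these classes, forming a basis of their span. Then $r\le b_1(M')+2$, and the span of all the $u_i$ contains $\eta=(\psi+\tau)/m$. Finally, $u_1$ and $u_2$ are represented by unions of faces, so they have bounded norm, and they vanish on each $c_W$.
\end{proof}

\section{Preliminaries on $L^2$--torsion}

Dehn filling can lower the Thurston norm in ways that are hard to follow with surfaces. So we will compare $M'$ with $M$ using a torsion whose coefficients come from $\pi_1(M)$.

\subsection{The polytope of a matrix}

Let $\D$ be a skew field and $H$ a free abelian group of finite rank. The group ring $\D[H]$, in which $H$ is central, has a skew field of fractions $\D(H)$. For $\phi\in\operatorname{Hom}(H,\R)$, let $\deg_\phi$ of a nonzero element of $\D[H]$ be the maximum of $\phi$ on its support. This extends to a homomorphism $\D(H)^\times\to\R$.

A square matrix $A$ over $\D[H]$ is {\it nonsingular} if it is invertible over $\D(H)$. Using the Dieudonn\'e determinant, we then set
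$$\delta_A(\phi)=\deg_\phi\det A,\qquad w_A(\phi)=\delta_A(\phi)+\delta_A(-\phi).$$
Part (1) of the next lemma, with its proof by the Euclidean algorithm, is Kielak's single polytope theorem \cite{Kie}.

\begin{lem}\label{single}
\begin{enumerate}
\item If $A$ is nonsingular, then $\delta_A$ is the support function of a lattice polytope $P(A)\subset H\otimes\R$.
\item Let $v\in H$ be primitive, and let $\bar A$ be the image of $A$ over $\D[H/v]$. If $\bar A$ is nonsingular, then so is $A$. In that case $\delta_{\bar A}(\phi)\le\delta_A(\phi)$ whenever $\phi(v)=0$, with equality if $\delta_A$ is linear near $\phi$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $H=H_0\oplus\Z v$, and let $v^*$ be the last coordinate. The ring $\D(H_0)[v^{\pm1}]$ is Euclidean, so elementary row operations over it make $A$ triangular. The product of the diagonal entries is a Laurent polynomial $\sum a_jv^j$ representing $\det A$. Since $v$ is central, we can set $v=1$ in all these operations. So $\sum a_j$ represents $\det\bar A$. When $\phi(v)=0$,
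$$\delta_A(\phi+tv^*)=\max_j\,(\deg_\phi a_j+tj).$$

This is convex in $t$, and $v^*$ can be any primitive integral class. Hence $\delta_A$ is convex. It is also a difference of support functions of two lattice polytopes. This proves (1).

For (2), we have $\deg_\phi\sum a_j\le\max_j\deg_\phi a_j$. If $\delta_A$ is linear near $\phi$, the maximum is attained only once, and equality holds.
\end{proof}

\subsection{Specialization}

\begin{prop}\label{spec}
Given $r$ and $\beta$, there is a constant $\beta'$ with the following property. Let $A$ be a square matrix over $\D[\Z^r]$. Let $p\colon\Z^r\to H$ be a surjection such that the image $\bar A$ over $\D[H]$ is nonsingular. If $P(A)$ lies in a cube of side $\beta$, then each edge of $P(\bar A)$ is parallel to a nonzero vector $p(a)$, where $a\in\Z^r$ has entries at most $\beta'$ in absolute value.
\end{prop}

\begin{proof}
We use induction on $r$. The map $p$ factors into quotients by primitive vectors. So $A$ and all intermediate images are nonsingular, by Lemma \ref{single}.

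Suppose $p$ kills the primitive direction $v$ of some edge of $P(A)$. There are only finitely many possibilities for $v$, given $r$ and $\beta$. For each of them fix a splitting $\Z^r\cong\Z^{r-1}\oplus\Z v$. By Lemma \ref{single}, the polytope of the image of $A$ over $\D[\Z^r/v]$ lies in the projection of $P(A)$. Its size is therefore bounded in terms of $r$ and $\beta$, and the induction hypothesis applies.

Suppose instead that $p$ kills no edge direction. Then for $\phi\in\operatorname{Hom}(H,\R)$ outside finitely many hyperplanes, $\phi\circ p$ is maximized on $P(A)$ at a single vertex. So $\delta_A$ is linear near $\phi\circ p$. Repeated use of Lemma \ref{single} gives $\delta_{\bar A}(\phi)=\delta_A(\phi\circ p)$. By continuity this holds for all $\phi$, so $P(\bar A)=p(P(A))$. Each edge of this projection is parallel to the image of an edge of $P(A)$.
\end{proof}

\subsection{Torsion and the Thurston norm}

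Let $M$ be a closed oriented irreducible $3$--manifold with infinite fundamental group $\pi$, and suppose it is not a graph manifold. Let $h\colon\pi\to H$ be a surjection with kernel $K$. We use the following result.

\begin{thm*}[Friedl--L\"uck, \cite{FL1,FL2}]
The Linnell ring $\D\supset\Z\pi$ is a skew field. It is the field of fractions of a crossed product $\D_K*H$, where $\D_K$ is the Linnell ring of $K$. The complex $C_*(M;\D)$ is acyclic, and its torsion $\rho$ satisfies
$$\deg_\phi\rho+\deg_{-\phi}\rho=x_M(\phi),\qquad\phi\in\operatorname{Hom}(H,\R).$$
\end{thm*}

The map $g\mapsto g\cdot h(g)$ extends to a ring homomorphism $\D_K*H\to\D[H]$ which preserves supports. It induces an embedding $\D\to\D(H)$ preserving degrees. So the same formula holds for the torsion of $C_*(M;\D(H))$.

Now let $W\subset M$ be a connected submanifold with nonempty boundary consisting of tori. Let $c\subset\partial W$ be a curve which is nontrivial in $\pi$. Since $\chi(W)=0$, the pair $(W,c)$ is simple homotopy equivalent to a relative $2$--complex with equally many $1$--cells and $2$--cells. Let $A_W$ be its boundary matrix, over $\Z\pi_1(W)$.

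Given any homomorphism $u\colon\pi_1(W)\to\Z^r$, let $A_W^u$ be the image of $A_W$ over $\D[\Z^r]$ under $g\mapsto g\cdot u(g)$. The complex $C_*(W;\D(\Z^r))$ is acyclic exactly when $A^u_W$ is nonsingular. Its torsion is then $\det A_W^u$ divided by $c\cdot u(c)-1$.

The degree of an acyclic torsion over a Laurent ring in one variable, with skew field coefficients, is at most the Thurston norm of the corresponding class \cite[Theorem 1.1]{F}. Apply this to a coordinate $u_i$ of $u$, putting the other variables into the coefficients. We get
\begin{equation}\label{upper}
w_{A_W^u}(u_i)\le x_W(u_i)+|u_i(c)|.
\end{equation}

\begin{lem}\label{glue}
Suppose $M$ is cut along a nonempty family of disjoint tori, each with nontrivial image in $\pi$. For each piece $W$, choose a curve $c_W$ as above. Then every $A_W^h$ is nonsingular, and
$$x_M(\phi)+\sum_W|\phi(h(c_W))|=\sum_Ww_{A_W^h}(\phi).$$
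\end{lem}

\begin{proof}
Each torus is acyclic over $\D(H)$, with trivial torsion. By the Mayer--Vietoris sequence the pieces are acyclic, and the torsion of $M$ is the product of their torsions.
\end{proof}

\section{Proof of the main theorem}

We first describe the polytope. In $\R^3$, put
$$e_i=(1,k_i,0),\qquad d=\sum_ie_i=(m,1,0),\qquad z=(0,0,1).$$
Let $P$ be the convex hull of the polygon $\sum_i[-e_i,e_i]$ and the four points $\pm d\pm2z$. The dual ball of $\|\cdot\|_{\mathbf k}$ is $P\times[-2,2]^{n-3}$. Let $\tau,\eta,\sigma$ be the three coordinate functions on $\R^3$, and let $V$ be the lattice they span.

\begin{lem}\label{shape}
\begin{enumerate}
\item The face of $P$ on which $\sigma$ is largest is a segment parallel to $d$.
\item For $1<i<m$, the polytope $P$ has a triangular facet with an edge parallel to $e_i$. These facets lie in pairwise nonparallel planes.
\item Let $\psi=m\eta-\tau$ and $q=\sum_i|mk_i-1|$. If $q|j|\le\max\{|a|,|c|\}$, then $\|a\tau+c\sigma+j\psi\|_{\mathbf k}=m|a|+2|c|$.
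\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is clear. For (2), choose $\phi$ with $\phi(e_i)=0$ and $\phi(d)>0$. The numbers $\phi(e_l)$ take both signs, so $\sum_l|\phi(e_l)|>\phi(d)$. Choose $\phi(z)>0$ such that $\phi(d)+2\phi(z)=\sum_l|\phi(e_l)|$. Then $\phi$ is largest on the triangle spanned by $d+2z$ and an edge of the polygon parallel to $e_i$. Different values of $i$ give nonproportional $\phi$.

For (3), the norm in question is
$$\max\Big\{\sum_i|a+j(mk_i-1)|,\ m|a|+2|c|\Big\}.$$
If $q|j|\le|a|$, all terms $a+j(mk_i-1)$ have weakly the same sign, and the first entry equals $m|a|$. If $q|j|\le|c|$, the first entry is at most $m|a|+|c|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose a compact oriented $3$--manifold realizes one of the first $\Lambda$ multiples of $\|\cdot\|_{\mathbf k}$.

\medskip\noindent{\bf Step 1: reduction to a closed irreducible manifold.}
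Cut along spheres and disks, and cap off spherical boundary components. The spheres and disks separate, since the norm is nondegenerate. So the dual ball is the product of the dual balls of pieces which are irreducible and have incompressible boundary.

A triangular face of a product of polytopes is parallel to one factor. Two distinct planes in $\R^3$ meet in a line, so by Lemma \ref{shape}(2) a single factor contains all the directions of $\R^3$. The other factors are then spanned by axes of the cube $[-2,2]^{n-3}$. Hence $V\subset H^1(M_0;\Z)$ for a single piece $M_0$, and $b_1(M_0)\le n$.

Form $M$ from $M_0$ as in Section 2. Since $\partial M_0$ has at most $b_1(M_0)$ components, we have $b=b_1(M)\le3n$. The restriction of $x_M$ to $V$ is $\lambda\|\cdot\|_{\mathbf k}$, for an integer $\lambda\le2\Lambda$. By Lemma \ref{shape}(3), the hypothesis (\ref{hyp}) holds.

Proposition \ref{bounded} now gives $M'$, $M''$ and classes $u_1,\dots,u_r$, with
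\begin{equation}\label{count}
r\le9n+128\Lambda^2+2<m-2.
\end{equation}
From now on, {\it bounded} means bounded in terms of $n,\Lambda$ and $m$.

Write $\eta|_{M'}=\sum t_lu_l$ with $t_l\in\Q$, and define
$$p\colon\Z^r\to\Q^3,\qquad p(a)=\Big(a_1,\ \sum_lt_la_l,\ a_2\Big).$$
Let $h=(\tau,\eta,\sigma)\colon\pi_1(M)\to\Z^3$, which is onto, and let $u=(u_1,\dots,u_r)$. Then $p\circ u=h$ on $H_1(M')$.

\medskip\noindent{\bf Step 2: for $1<i<m$, there is a bounded vector $a^{(i)}\in\Z^r$ such that $p(a^{(i)})$ is a nonzero multiple of $e_i$.}

Suppose first that $M'=M$. The image under $u$ of the dual Thurston ball of $M$ is a lattice polytope of bounded size. Its image under $p$ is $\lambda P$, which has an edge parallel to $e_i$. So an edge vector of the former polytope will do.

Now suppose $M'\ne M$. The Thurston norm of a closed graph manifold is a sum of absolute values of linear functions \cite{C}. The dual ball of such a norm, restricted to any subspace, has no triangular face. So $M$ is not a graph manifold, and Lemma \ref{glue} applies. In terms of Minkowski sums, it says that
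\begin{equation}\label{mink}
\lambda P+\sum_W[-h(c_W),h(c_W)]=\sum_W\big(P(A_W^h)+(-P(A_W^h))\big).
\end{equation}
Here $W$ runs over the components of $M'$ and $M''$. Each $h(c_W)$ is a multiple of $(0,1,0)$, since $\tau$ and $\sigma$ vanish on $c_W$.

Let $W$ be a component of $M''$. By (\ref{upper}) and Proposition \ref{bounded}(2), the function $\sigma$ is constant on $P(A_W^h)$. So $P(A_W^h)$ is a Minkowski summand of the face of (\ref{mink}) on which $\sigma$ is largest. By Lemma \ref{shape}(1), all edges of that face are parallel to $d$ or to $(0,1,0)$. Hence no edge of $P(A_W^h)$ is parallel to $e_i$.

The edge directions of a Minkowski sum are exactly those of its summands, and the left side of (\ref{mink}) has an edge parallel to $e_i$. Therefore $P(A_W^h)$ has such an edge for some component $W$ of $M'$.

The matrix $A_W^h$ is the image of $A_W^u$ under $p$. In particular $A_W^u$ is nonsingular. By (\ref{upper}) and Proposition \ref{bounded}(3), the polytope $P(A_W^u)$ lies in a cube of bounded side. Proposition \ref{spec}, with $H=p(\Z^r)$, gives the vector $a^{(i)}$.

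\medskip\noindent{\bf Step 3: the relation.}
By (\ref{count}), the $m-2$ vectors $a^{(i)}\in\Z^r$ are linearly dependent. They are bounded, so there is a relation $\sum_i\nu_ia^{(i)}=0$ with bounded integers $\nu_i$, not all zero.

The first coordinate of $e_i$ is $1$. Thus $p(a^{(i)})=a^{(i)}_1e_i$, where $a^{(i)}_1$ is a bounded nonzero integer. Apply $p$ to the relation and take second coordinates. We obtain
$$\sum_{i=2}^{m-1}\nu_i\,a_1^{(i)}\,k_i=0.$$
The integers $n_i=\nu_ia_1^{(i)}$ are bounded and not all zero, as required.
\end{proof}

\end{document}
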